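\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bB}{\mathbb B}\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\ol}{\overline}\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\PU}{PU}\DeclareMathOperator{\End}{End}
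\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Finiteness of linear submanifolds and ball quotients]
{Finiteness of non-arithmetic linear submanifolds\\
and a dimension bound for ball quotients\\ of Deligne--Mostow type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in each stratum of holomorphic Abelian differentials the complex
linear submanifolds with irreducible non-arithmetic monodromy of rank at least
three have bounded degree. Each genus therefore yields only finitely many
commensurability classes of non-arithmetic lattices in $\PU(1,n)$ with $n\ge2$.

We also bound the Deligne--Mostow--Thurston construction in all genera at once.
A ball quotient that is uniformized by the periods of a family of curves,
degenerating in codimension one only along reflection mirrors, has dimension at
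most an absolute constant. In dimension at least two, only finitely many
arithmetic commensurability classes arise in this way.
\end{abstract}
\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A linear submanifold of a stratum $\Omega\mathcal M_g(\mu)$ is an irreducible
algebraic subvariety that is locally a finite union of complex linear subspaces in
period coordinates, see \cite{Mo08}, \cite{CMS}. In this paper all differentials
are holomorphic, and marked points of order zero are allowed. Two kinds of examples
have driven the theory:
\begin{itemize}
\item the $\mathrm{GL}_2^+(\bR)$-orbit closures, which have real equations and are
algebraic by \cite{Fi16}, and
\item the strata of $k$-differentials of finite area, among them the ball quotients
of Deligne--Mostow and Thurston (\cite{DM86}, \cite{Mos86}, \cite{Th98}).
\end{itemize}
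Linear submanifolds are thus one of the few sources of non-arithmetic lattices in
$\PU(1,n)$. For $n=1$, the Teichm\"uller curves in genus two already give
infinitely many commensurability classes \cite{McM03}. For $n=2,3$ finitely many
classes are known (see \cite{DPP16}, \cite{Der20}, \cite{Yu}), and for $n\ge4$
none. Costantini, M\"oller and Schwab \cite{CMS}, following \cite{GP17}, ask for
further examples among strata of $k$-differentials. Our goal is to determine
limits on what linear submanifolds can produce, first in a fixed genus and then in
all genera.

We fix some notation. The tangent spaces of a linear submanifold $M$ form a local
system $T$ in relative cohomology. Let $V\subset H^1(X,\bC)$ be its image and let
$\fm\subset\End H^1(X,\bC)$ be the Lie algebra of the Zariski closure of the
monodromy of $M$. We call $M$ \emph{simple} if $V$ is an irreducible $\fm$-module
on which the area form is indefinite, and we write $(p,q)$ for the signature. In
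this case exactly one non-compact simple ideal $\fm_1$ of $\fm$ acts non-trivially
on $V$, see Lemma~\ref{le:T}. We let
\[
r(M)=\#\{\text{non-compact ideals among the Galois conjugates of }\fm_1\}.
\]
If $r(M)=1$, the monodromy in the factor $\fm_1$ lies in an arithmetic lattice.
Degrees refer to any fixed projective embedding of the coarse space of the stratum.

\begin{theorem}\label{thm:finite}
In each stratum, the simple linear submanifolds $M$ that satisfy one of the
following conditions have bounded degree.
\begin{itemize}
\item[(a)] $r(M)\ge2$ and $\dim V\ge3$.
\item[(b)] $r(M)\ge3$.
\item[(c)] $\fm$ acts on $V$ as $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$, and
$p,q\ge2$ with $(p,q)\ne(2,2)$.
\end{itemize}
Only finitely many of them have the property that $V$ occurs with multiplicity one
in the $\fm$-module $H^1(X,\bC)$.
\end{theorem}

For orbit closures this is contained in the finiteness theorem of
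Eskin--Filip--Wright \cite{EFW18}. Their proof uses the
$\mathrm{GL}_2^+(\bR)$-action, which does not preserve a submanifold with complex
equations. Baldi and Urbanik \cite{BU} gave a second proof, building on
\cite{BKU24}. It combines the Ax--Schanuel theorem with Filip's characterization of
orbit closures by real multiplication and torsion. We take the idea of using
Ax--Schanuel from their work. In place of Filip's characterization and the resulting
dimension count we use an argument with the monodromy Lie algebra.

\medskip
\paragraph{\textbf{Ball quotients in a fixed genus}}
The first application is that the infinite series of Teichm\"uller curves has no
analog in higher dimension.

\begin{cor}\label{cor:ball}
For each $g$, only finitely many commensurability classes of non-arithmetic lattices
in the groups $\PU(1,n)$, $n\ge2$, occur as the projectivized monodromy on $V$ of a
linear submanifold in genus $g$.
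\end{cor}

The period map is not required to be a covering here. The corollary thus includes
the situation of \cite{GP17}, where a stratum may only map to a ball quotient.

\medskip
\paragraph{\textbf{Ball quotients in all genera}}
The lists of Deligne--Mostow and Thurston are finite for $n\ge2$ and end in
dimension nine. One might hope to go much further by replacing cyclic covers of the
line with other families of curves, of arbitrarily large genus. A \emph{mirror} of a
lattice $\Gamma\subset\PU(1,n)$ is the fixed hyperplane in the ball $\bB^n$ of a
complex reflection in $\Gamma$. The \emph{tautological variation} on $\bB^n$ is the
trivial bundle $\bC^{1,n}$, with the tautological line as its $(1,0)$-part and the
orthogonal complement as its $(0,1)$-part.

\begin{definition}\label{def:DM}
A lattice $\Gamma\subset\PU(1,n)$, $n\ge2$, is \emph{of Deligne--Mostow type} if
there are
\begin{itemize}
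\item a closed analytic subset $D\subsetneq\bB^n$ whose components of codimension one
are mirrors of $\Gamma$, and
\item a holomorphic family of smooth compact curves over a covering space of
$\bB^n\setminus D$ whose first cohomology contains the tautological variation as a
polarized subvariation.
\end{itemize}
\end{definition}

All lattices with $n\ge2$ that satisfy the condition INT of \cite{DM86} or
$\Sigma$INT of \cite{Mos86} are of this type. More generally, the definition applies
whenever the periods identify a projectivized linear submanifold with a Zariski open
subset of $\Gamma\backslash\bB^n$ and the missing divisors have non-trivial isotropy.
There is no condition on the genus, on automorphisms of the curves or on
arithmeticity.

\begin{theorem}\label{thm:dim}
There is an absolute constant $N$ such that $\PU(1,n)$ contains no lattice of
Deligne--Mostow type for $n>N$. Moreover, the arithmetic lattices of
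Deligne--Mostow type, in all dimensions and genera together, form finitely many
commensurability classes.
\end{theorem}

The proof compares two estimates. The Schwarz lemma on Teichm\"uller space forces
the curves to degenerate often, by an amount that does not depend on the genus. This
is a quantitative relative of the theorem of Antonakoudis \cite{Ant17} that $\bB^2$
has no holomorphic isometric embedding into Teichm\"uller space. On the other hand,
mirrors are rare in high dimension. Let $\cA_\Gamma$ be the quotient by $\Gamma$ of
the disjoint union of all mirrors. We use the metric of holomorphic curvature $-4$,
and volumes are orbifold volumes that take generic isotropy groups into account.

\begin{theorem}\label{thm:mirrors}
There are absolute constants $C>0$ and $\theta<1$ such that
\[
\vol(\cA_\Gamma)\le C\,\theta^n\vol(\Gamma\backslash\bB^n)
\]
for every $n\ge2$ and every lattice $\Gamma\subset\PU(1,n)$.
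\end{theorem}

For arithmetic lattices over imaginary quadratic fields, Maeda \cite{Ma} estimated
the contribution of mirrors by means of Hirzebruch--Mumford volumes. We estimate
volumes of tubes instead, in the spirit of \cite{HT02}. The last statement of
Theorem~\ref{thm:dim} uses Benjamini--Schramm convergence \cite{FHR} in the same way
as the treatment of real reflection groups in \cite{Rai}.

Our results construct no new lattices. They leave open whether infinitely many
non-arithmetic classes occur as the genus grows, and we have not computed~$N$. The
condition on $D$ cannot be dropped from the last statement of
Theorem~\ref{thm:dim}. Indeed, the nine-dimensional Deligne--Mostow quotient contains
totally geodesic threefolds in infinitely many commensurability classes, and they are
all linear.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The monodromy of a linear submanifold}\label{sec:mon}

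This section collects the restrictions that Hodge theory places on monodromy. We add
a level three structure, so that the stratum becomes a smooth quasi-projective
variety $S$. It suffices to prove Theorem~\ref{thm:finite} on this finite cover.

\subsection{Monodromy algebras}
For $x=(X,\omega)\in S$ with set of marked points $\Sigma$ let
$E=H^1(X,\Sigma;\bC)$. Let $R\subset E$ be the kernel of the map to $H^1(X,\bC)$. The
monodromy on $R$ is trivial. Let $F\subset E$ be the space of classes of holomorphic
one-forms. Then
\[
E=H\oplus R,\qquad H:=F\oplus\ol F\cong H^1(X,\bC).
\]
We give $F$ degree one and $\ol F\oplus R$ degree zero, and we denote the induced
degree of endomorphisms by an upper index. The group $\Aut(\bC)$ acts on $E$, $R$ and
$H=E/R$ through their rational structures. Period coordinates identify $T_xS$ with
$E$ in such a way that $\nabla_v\omega=v$. Since $\nabla$ has regular singularities,
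flat subbundles over an algebraic base are algebraic.

Let $Z\to S$ be a morphism from a smooth connected variety, with a base point over
$x$. We call the complex Lie algebra $\fg\subset\End(E)$ of the Zariski closure of
its monodromy a \emph{monodromy algebra} at $x$. By \cite{De71} and \cite{An92}, it
is a rational mixed Hodge substructure of $\End(E)$ with semisimple image in
$\End(E/R)$. Hence $\fg$ is graded and
\begin{equation}\label{eq:levi}
\fg=\fl\oplus\fu,\qquad \fl\subset\End(H)\ \text{semisimple},\qquad
\fu\subset\Hom(H,R).
\end{equation}
Both $\fl\subset\End(E/R)$ and $\fu\subset\Hom(E/R,R)$ are defined over $\bQ$.
Complex conjugation exchanges $\fl^1$ and $\fl^{-1}$. By the Hodge--Riemann
relations, the trace form pairs every graded subspace $C\subset\fl$ perfectly with
$\ol C$.

Consequently each simple ideal of $\fl$ is graded and real, and it is compact if and
only if it lies in degree zero. A non-compact simple ideal is generated by its parts
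of degree $\pm1$. \emph{Every simple ideal of $\fl$ has a non-compact Galois
conjugate}, since otherwise the integral monodromy would have finite image in the
corresponding $\bQ$-simple factor.

The following observation goes back to Satake \cite{Sa65}. Let
$\fa_1,\dots,\fa_t\subset\fl$ be commuting graded simple subalgebras, none contained
in degree zero. Let $z_j\in\fa_j$ be the element that induces the grading of
$\fa_j$. For an irreducible module of $\bigoplus\fa_j$ let $\ell_j$ be the difference
between the extreme eigenvalues of $z_j$. We have $\ell_j\ge1$ if $\fa_j$ acts
non-trivially.

\begin{lemma}\label{le:length}
\begin{itemize}
\item[(i)] Every constituent of $H$ has $\sum\ell_j\le1$. Every submodule of
$\fa_jH$ is graded.
\item[(ii)] Every constituent of $\fl$ has $\sum\ell_j\le2$.
\item[(iii)] An element of $\fl^{-1}$ that commutes with $\fa_j$ kills $\fa_jH$.
\end{itemize}
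\end{lemma}

\begin{proof}
The degree operator minus $\sum z_j$ commutes with all $\fa_j$. So $H$ and $\fl$ are
sums of graded irreducible modules, on each of which the degree is $\sum z_j$ plus a
constant. The inequalities follow, since the degrees of $H$ lie in $\{0,1\}$ and
those of $\fl$ in $\{-1,0,1\}$. On a non-trivial constituent of $H$ the constant is
determined by the isomorphism type, which completes (i). Finally, $\fl^{-1}$ kills
the degree zero part of $\fa_jH$, and this part generates $\fa_jH$ under $\fa_j$.
\end{proof}

\subsection{The tangent local system}
We write $\fh$ for the monodromy algebra of the smooth locus of a linear submanifold
$M$. Its semisimple part in \eqref{eq:levi} is $\fm$.

\begin{lemma}\label{le:T}
Let $M$ be simple. Exactly one non-compact simple ideal $\fm_1$ acts non-trivially
on $V$. Moreover $T=V\oplus(T\cap R)$, and $V$ generates $T$ as an $\fh$-module.
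\end{lemma}

\begin{proof}
If only compact ideals acted, the area form on the irreducible module $V$ would be a
multiple of a definite form. Uniqueness is Lemma~\ref{le:length}(i). The
decomposition of $T$ is the isotypic decomposition under $\fm$. For the same reason,
the submodule generated by $V$ is the smallest $\fh$-submodule of $E$ that projects
onto $V\subset E/R$. These submodules therefore form a local system. It contains
$\omega\in V\cap F$ at every point, hence it contains $T$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sequences of linear submanifolds}\label{sec:seq}

The goal of this section is to reduce Theorem~\ref{thm:finite} to a statement at a
single point. For each simple $M$ we choose $\sigma\in\Aut(\bC)$ as follows. If
$r(M)\ge2$, we require $\sigma(\fm_1)$ to be non-compact and different from $\fm_1$.
If $r(M)=1$, we take $\sigma=\mathrm{id}$. In both cases
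$T^\sigma=V^\sigma\oplus(T^\sigma\cap R)$ is a graded $\fh$-module by
Lemma~\ref{le:length}(i). For a monodromy algebra $\fg=\fl\oplus\fu$ containing $\fh$
at a smooth point of $M$ we consider the condition
\begin{equation}\label{eq:star}\tag{$*$}
\begin{aligned}
&\text{every $Y\in\fu^{-1}$ with $Y\omega=0$ preserves $T^\sigma$, and}\\
&\text{every $Y\in\fl^{-1}$ with $Y\omega=0$ preserves all $\fm$-submodules of $H$.}
\end{aligned}
\end{equation}

\begin{prop}\label{prop:seq}
Let $(M_i)$ be a sequence of distinct simple linear submanifolds of $S$. Suppose
that their degrees tend to infinity, or that $V$ has multiplicity one for each of
them. Then at some smooth point of some $M_i$ there is a monodromy algebra
$\fg\supset\fh$ that satisfies \eqref{eq:star} and does not preserve $T$.
\end{prop}

\begin{prop}\label{prop:lie}
Let $M$ satisfy (a), (b) or (c) of Theorem~\ref{thm:finite}. Then every monodromy
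algebra $\fg\supset\fh$ that satisfies \eqref{eq:star} preserves $T$.
\end{prop}

Theorem~\ref{thm:finite} follows at once from these two propositions. We prove the
first one here and the second one in Section~\ref{sec:lie}. We use two known
results.
\begin{itemize}
\item \emph{First integrals} \cite{Bo06}. For an algebraic foliation on an
irreducible variety there is a dominant rational map whose fiber through a very
general point has the same Zariski closure as the leaf through that point.
\item \emph{Ax--Schanuel} (\cite[Theorem~1.1]{BT}, see also \cite{BCFN}). Let
$Z\to S$ be as in Section~\ref{sec:mon}, and let $G$ be the Zariski closure of its
monodromy. Let $\Lambda$ be a leaf of flat frames in the frame bundle of $E$ over
$Z$. Its Zariski closure $P$ is a $G$-torsor over $Z$. If $U\subset\Lambda$ is a
connected complex submanifold with Zariski dense image in $Z$, then
$\dim\ol U^{\mathrm{Zar}}\ge\dim U+\dim G$.
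\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:seq}]
\emph{Step 1: a foliation.} Let $M_i'$ be a connected finite \'etale cover of the
smooth locus of $M_i$ whose monodromy has connected Zariski closure. Then $T$ and
$T^\sigma$ are local systems on $M_i'$. By the theorem of the fixed part
\cite{De71}, so is the space $K\subset\End(E/R)$ of endomorphisms of degree zero that
commute with $\fm$. Passing to a subsequence, we assume that $m=\dim T$ and $\dim K$
do not depend on $i$. The triple $(T,T^\sigma,K)$ defines a morphism from $M_i'$ to a
fixed product of three Grassmann bundles $\cG\to S$. Let $L_i$ be its image. We write
points of $\cG$ as $(x,s)$ with $s=(T,T',K)$.

Let $\cN\subset\cG$ be minimal among the Zariski closed subsets that contain
infinitely many $L_i$, and discard the other indices. Then $\cN$ is irreducible, and
every non-empty Zariski open subset of $\cN$ meets almost all $L_i$. In particular
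\begin{equation}\label{eq:closed}
\omega\in T\qquad\text{and}\qquad KF\subset F
\end{equation}
hold on all of $\cN$.

Using the connection, we write tangent vectors to $\cG$ as $(v,\dot s)$ with $v\in E$
and $\dot s=(\dot T,\dot T',\dot K)$ vertical. At smooth points of $\cN$ the vectors
$(v,0)$ with $v\in T$ are tangent to $\cN$, because this is true along the $L_i$.
Conversely, differentiating $\omega\in T$ shows that every tangent vector to $\cN$
satisfies
\begin{equation}\label{eq:v}
v\equiv\dot T(\omega)\pmod T.
\end{equation}
The horizontal tangent vectors of $\cN$ are thus exactly the $(v,0)$ with $v\in T$.
They define an algebraic foliation $\cL$ of rank $m$.

\emph{Step 2: the Zariski closures of the leaves.} By \cite{Bo06} and generic
topological triviality \cite{Ve76}, there is a smooth dense Zariski open subset
$\cN^\circ\subset\cN$ with a smooth morphism $\pi\colon\cN^\circ\to B$ that has the
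following properties. It is a topological fiber bundle with connected fibers, it is
constant on the leaves of $\cL$, and its very general fiber contains a Zariski dense
leaf. For $y\in\cN^\circ$ let $Z$ be the fiber through $y$ and let $\fg_y$ be the
monodromy algebra of $Z\to S$. The $\fg_y$ form a local system on $\cN^\circ$, hence
an algebraic subbundle of $\End(E)$. We claim that after shrinking $\cN^\circ$ we
have, for all $y=(x,s)$,
\begin{equation}\label{eq:orbit}
\{\dot s:(v,\dot s)\in T_yZ\}=\fg_y\cdot s.
\end{equation}

This condition is constructible. So it suffices to prove it on a dense open subset of
each fiber $Z$ that contains a dense leaf. Expressing $s$ in a frame gives a
$G$-equivariant morphism $\varphi$ from $P$ to a fixed product of Grassmannians. Let
$U\subset\Lambda$ be the lift of a small open piece of the dense leaf. Since the leaf
is horizontal, $\varphi$ takes a constant value $s_0$ on $U$, and hence on
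$\ol U^{\mathrm{Zar}}$. The fibers of the dominant map $\ol U^{\mathrm{Zar}}\to Z$
thus lie in cosets of the stabilizer of $s_0$. Ax--Schanuel gives
\[
\dim Z-m\ge\dim(G\cdot s_0).
\]
Dominance also shows that $\varphi$ has values in $G\cdot s_0$ over a dense open
subset of $Z$. There, the left side of \eqref{eq:orbit} is contained in the right
side. The left side has dimension $\dim Z-m$ by Step~1, and the claim follows.

Shrinking $\cN^\circ$ does not change the algebras $\fg_y$. We shrink once more so
that $\dim(F\cap T')$ is constant on $\cN^\circ$, and so that $\fg_yT\subset T$ holds
either everywhere or nowhere. We discard the finitely many $L_i$ that miss
$\cN^\circ$. The preimage of $\cN^\circ$ in $M_i'$ maps to a single fiber of $\pi$.
Hence $\fh\subset\fg_y$ for $y\in L_i\cap\cN^\circ$.

\emph{Step 3: $\fg_y$ does not preserve $T$.} Suppose it does. By \eqref{eq:orbit}
and \eqref{eq:v}, each fiber $Z$ then has image of dimension at most $m$ in $S$. So
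every $M_i$ is the closure of the image of a fiber of $\pi$, and the degrees are
bounded.

It remains to exclude the case of multiplicity one. Fix $y\in L_i\cap\cN^\circ$ and
use a flat trivialization near $y$. For $y'\in\cN^\circ$ close to $y$ we have
$\fg_{y'}=\fg_y\supset\fh$, so $T_{y'}$ is an $\fh$-submodule close to $T_y$. It is
therefore isomorphic to $T_y$ as an $\fm$-module and contains the unique copy of $V$
in $E$. By Lemma~\ref{le:T} it equals $T_y$. Now \eqref{eq:v} shows that the image of
$\cN$ in $S$ has dimension $m$. Thus all $M_i$ coincide, a contradiction.

\emph{Step 4: condition \eqref{eq:star}.} Let $y\in L_i\cap\cN^\circ$ and let
$Y\in\fg_y^{-1}$ satisfy $Y\omega=0$. By \eqref{eq:orbit} there is a tangent vector
$(v,Y\cdot s)$, and $v\in T$ by \eqref{eq:v}. So the vertical vector $(0,Y\cdot s)$
is tangent to $\cN$. Along this vector $F$ does not move. Differentiating local
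sections of the bundle $F\cap T'$ and the inclusion $KF\subset F$ yields
\[
Y(F\cap T^\sigma)\subset T^\sigma+F\quad\text{in }E,\qquad
[Y,K]F\subset F\quad\text{in }E/R.
\]
Since $Y$ has degree $-1$ and $T^\sigma$ is graded, $Y$ preserves $T^\sigma$. For
$Y\in\fl^{-1}$ we get $[Y,K]=0$, so $Y$ preserves all graded $\fm$-submodules of $H$.

Let $H_0\subset H$ be the part killed by all non-compact ideals of $\fm$. Then
$F\cap H_0$ is a graded submodule, and it follows that $Y$ kills $H_0$. Every
irreducible submodule of $H$ is graded or lies in $H_0$, by
Lemma~\ref{le:length}(i). This proves \eqref{eq:star}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Rigidity of the tangent space}\label{sec:lie}

In this section we prove Proposition~\ref{prop:lie} and deduce
Corollary~\ref{cor:ball}. Throughout, $\fg=\fl\oplus\fu$ contains $\fh$ and satisfies
\eqref{eq:star}. We treat the two summands separately.

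\subsection{Relative periods}
\begin{lemma}\label{le:u}
If $r(M)\ge2$ or $p\ge2$, then $\fu V\subset T\cap R$.
\end{lemma}

\begin{proof}
Let $W=V^\sigma$. Since $\fu$ is defined over $\bQ$, it suffices to show
$\fu W\subset T^\sigma\cap R$. Let $U\subset\fu$ be a graded irreducible
$\fm$-submodule with $UW\ne0$. Restriction to $W$ maps $U$ isomorphically onto
$W^*\otimes\rho\subset\Hom(W,R)$ for some $\rho\in R$, and it maps $U^{-1}$ onto
$(W\cap F)^*\otimes\rho$. If $r(M)\ge2$, then $W\not\cong V$ and $U$ kills $V$.
Otherwise $W=V$ and $\dim(W\cap F)\ge2$. In both cases some non-zero $Y\in U^{-1}$
kills $\omega$. By \eqref{eq:star} we conclude $\rho\in T^\sigma$.
\end{proof}

\subsection{Absolute periods}
Let $\fs\subset\fl$ be the subalgebra of elements that preserve all $\fm$-submodules
of $H$. It contains $\fm$ and is stable under $\Aut(\bC)$. If $H=\bigoplus U_k$ is a
decomposition into irreducible modules, then $\fs\subset\bigoplus\End(U_k)$. Hence at
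most one non-compact ideal of $\fm$ acts non-trivially on any constituent of $\fs$.

Call a graded irreducible $\fm$-submodule $C\subset\fl$ \emph{transverse} if
$C\cap\fs=0$. Then $\ol C\cong C^*$ is transverse too. By \eqref{eq:star},
\begin{equation}\label{eq:inj}
Y\mapsto Y\omega\quad\text{is injective on $C^{-1}$ for every transverse $C$.}
\end{equation}
If $\fl\ne\fs$, then some simple ideal of $\fl$ is not contained in $\fs$. After
Galois conjugation we may take it to be non-compact. Any non-compact simple ideal
$\ff\not\subset\fs$ satisfies $\ff^{-1}\not\subset\fs$, because $\ff^{-1}$ and its
complex conjugate generate $\ff$.

\begin{lemma}\label{le:nonarith}
If $r(M)\ge2$ and $\fl\ne\fs$, then $r(M)=2$ and $\dim V=2$.
\end{lemma}

\begin{proof}
Let $\fm_1,\dots,\fm_r$ be the non-compact Galois conjugates of $\fm_1$. Let $\cF_j$
be the set of simple ideals of $\fl$ that are not contained in $\fs$ and do not
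commute with $\fm_j$. Its members are non-compact, since $\fm_j$ is generated in
degrees $\pm1$.

If a non-compact simple ideal $\ff$ commutes with $\fm_1$, then $\ff^{-1}$ kills
$\omega$ by Lemma~\ref{le:length}(iii), and so $\ff\subset\fs$. Hence $\cF_1$
contains all non-compact simple ideals outside $\fs$. In particular
$\cF_1\ne\emptyset$ and $\cF_j\subset\cF_1$. The sets $\cF_j$ are Galois conjugate
and finite, so they are all equal. Fix $\ff\in\cF_1$.

We claim that for $j\ne k$ there is a graded irreducible submodule
$C_{jk}\subset\ff$ on which both $\fm_j$ and $\fm_k$ act non-trivially. Otherwise
$\ff=\ff_0\oplus\ff_j\oplus\ff_k$, where $\ff_j=[\fm_j,\ff]$ and $\ff_k=[\fm_k,\ff]$
are non-zero and $\ff_0$ commutes with both ideals. Both ideals act non-trivially on
every constituent of $\ff_j\otimes\ff_k$, so $[\ff_j,\ff_k]=0$. Moreover
$[\ff_0,\ff_j]\subset\ff_j$. The subalgebra generated by $\ff_j$ is then a non-zero
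ideal of $\ff$ that commutes with $\ff_k$. This contradicts simplicity and proves the
claim.

The module $C_{jk}$ is transverse. By Lemma~\ref{le:length}(ii) it has
$\ell_j=\ell_k=1$, it has non-zero parts of degree $1$ and $-1$, and no other
non-compact ideal acts on it. If $r\ge3$, then $C_{23}^{-1}$ commutes with $\fm_1$
and kills $\omega$, contrary to \eqref{eq:inj}. So $r=2$.

Now write
\[
C=C_{12}=A_1\otimes A_2\otimes A_c\qquad\text{and}\qquad V=V_1\otimes V_c,
\]
where the indices refer to $\fm_1$, to $\fm_2$ and to the sum of the compact ideals.
Denote the top and bottom eigenspaces of $z_j$ by $+$ and $-$. Then
$C^{-1}=A_1^-\otimes A_2^-\otimes A_c$ and $V\cap F=V_1^+\otimes V_c$.

The action map $C\otimes V\to H$ is non-zero by \eqref{eq:inj}. The ideal $\fm_2$
acts non-trivially on every constituent of its image, so $\fm_1$ acts trivially there
by Lemma~\ref{le:length}(i). Therefore $A_1\cong V_1^*$, and the action factors
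through the contraction $A_1\otimes V_1\to\bC$. The same argument for
$\ol C\cong C^*$ gives $A_1^*\cong V_1^*$. Thus $V_1$ carries a non-degenerate
invariant bilinear form $b$. The eigenvalues of $z_1$ on $V_1$ are then $\pm\frac12$,
and $V_1^+$ is isotropic for $b$.

View $\omega$ as a linear map $V_c^*\to V_1$. Its image lies in $V_1^+$ and so it is
isotropic. This holds at all nearby points of $M$ as well, where $\omega$ ranges over
an open subset of $V=\Hom(V_c^*,V_1)$. Since $b\ne0$, we get $\dim V_c=1$. Finally,
if $\dim V_1^+\ge2$, some non-zero $a\in A_1^-=(V_1^+)^*$ vanishes on $\omega$. Then
$a\otimes A_2^-\otimes A_c$ kills $\omega$, contrary to \eqref{eq:inj}. Hence
$\dim V=2\dim V_1^+=2$.
\end{proof}

\begin{lemma}\label{le:arith}
If $M$ satisfies (c), then $\fl=\fs$.
\end{lemma}

\begin{proof}
Otherwise there is a transverse $C$ with $C^{-1}\ne0$. Choose bases
$e_1=\omega,e_2,\dots,e_p$ of $V\cap F$ and $f_1,\dots,f_q$ of $V\cap\ol F$. In the
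symplectic case take them dual to each other, and allow only $i=j$ in what follows.
Let $\fa_{ij}=\mathfrak{sl}(\bC e_i\oplus\bC f_j)\subset\fm_1$, and let
$h_{ij}\in\fa_{ij}$ act by $1$ on $e_i$ and by $-1$ on $f_j$.

Let $\lambda$ be a weight of the diagonal Cartan subalgebra of $\fm_1$ on $C^{-1}$.
Its weight vectors have lowest weight for every $\fa_{ij}$, so $\lambda(h_{ij})\le0$.
Suppose equality holds for some $(i,j)$. Permuting the bases by an element of the
Weyl group, which preserves $C^{-1}$, we find a non-zero vector in $C^{-1}$ that
commutes with $\fa_{11}$. It kills $\omega$ by Lemma~\ref{le:length}(iii), contrary
to \eqref{eq:inj}. Hence $\lambda(h_{ij})\le-1$ for all $(i,j)$.

Applied to $\fa_{11},\fa_{22},\fa_{33}$, Lemma~\ref{le:length}(ii) now excludes
$\min(p,q)\ge3$. So $\min(p,q)=2$ and $p\ne q$, and thus $\fm_1=\mathfrak{sl}(V)$.
Applied to commuting pairs, the same lemma shows that $\lambda(h_{ij})=-1$ for all
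$(i,j)$ and that $C^1\ne0$. These equations determine $\lambda$. It is the lowest
weight of $\bigwedge^pV^*$, so $C$ is a multiple of $\bigwedge^pV^*$ as an
$\fm_1$-module. Since $C^1\ne0$, the same holds for $\ol C\cong C^*$. Then
$\bigwedge^pV$ is self-dual, which forces $p=q$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
Lemmas~\ref{le:nonarith} and~\ref{le:arith} give $\fl=\fs$, so $\fl V\subset V$.
Lemma~\ref{le:u} gives $\fu V\subset T$. Since $\fg$ kills $R$, the claim follows
from Lemma~\ref{le:T}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Forgetting the marked points of order zero maps $M$ dominantly to a linear
submanifold with the same $V$ and with commensurable monodromy. So there are only
finitely many strata to consider.

If the projectivized monodromy $\Gamma$ on $V$ is a lattice in $\PU(1,n)$, then $M$
is simple by Borel density. If moreover $r(M)=1$, the adjoint $\bQ$-simple group
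containing $\fm_1$ has $\PU(1,n)$ as its only non-compact real factor. A finite index
subgroup of $\Gamma$ then lies in an arithmetic lattice, and $\Gamma$ is arithmetic.
The submanifolds in question therefore satisfy (a) and have bounded degree.

Subvarieties of bounded degree lie in finitely many algebraic families. By
\cite{Ve76}, the images of the fundamental groups of their smooth loci form finitely
many conjugacy classes of subgroups in the fundamental groups of the components of
$S$. Each such subgroup has finitely many irreducible constituents in $H^1(X,\bC)$ up
to isomorphism, and $V$ is one of them.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The volume of the mirror arrangement}\label{sec:mirrors}

Our goal here is Theorem~\ref{thm:mirrors}. A tube of fixed radius around a mirror
is exponentially larger than the mirror, so the task is to bound the overlaps of
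these tubes. Mirrors can be arbitrarily close to each other. We show that such
clustering affects at most half of $\cA_\Gamma$, and that the overlaps over the
remaining part grow only polynomially in $n$.

Let $\ip{\,,}$ be the negative of the form on $\bC^{1,n}$. We represent points of
$\bB^n$ by vectors with $\ip{x,x}=-1$. We write mirrors as
$B_e=\{x:\ip{x,e}=0\}$ with $\ip{e,e}=1$, and choose one such \emph{root} $e$ for
each mirror. Then $\sinh d(x,B_e)=|\ip{x,e}|$. In terms of the foot point on $B_e$
and the distance $t$ to $B_e$, the volume of $\bB^n$ is
\begin{equation}\label{eq:tube}
2\pi\sinh t\,\cosh^{2n-1}t\;dt\;d\!\vol_{B_e}.
\end{equation}
Each $x$ defines a positive definite norm $\|w\|_x^2=\ip{w,w}+2|\ip{x,w}|^2$. For
each root we fix a reflection $\tau_e(v)=v+(\zeta_e-1)\ip{v,e}e$, $\zeta_e\ne1$,
that represents an element of~$\Gamma$.

For distinct roots $e,f$ let $w_{e,f}=f-\ip{f,e}e$. For $x\in B_e$ we have
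\begin{equation}\label{eq:w}
\|w_{e,f}\|_x^2=1-|\ip{e,f}|^2+2|\ip{x,f}|^2.
\end{equation}
Let $P$ be a plane spanned by $e$ and another root. The vectors $w_{e,f}$ with
$f\in P$ are proportional. Since the mirrors are locally finite, there is a shortest
one, which we call $w_P$. We put
\[
U_P(t)=\{x\in B_e:\|w_P\|_x<t\}.
\]

\begin{lemma}\label{le:disjoint}
There is an absolute constant $\eta>0$ such that, for every root $e$, the sets
$U_P(3\eta)\subset B_e$ are pairwise disjoint.
\end{lemma}

We call a point of $B_e$ \emph{thin} if it lies in some $U_P(\eta)$, and \emph{thick}
otherwise. This defines a decomposition
$\cA_\Gamma=\cA^{\mathrm{thin}}\sqcup\cA^{\mathrm{thick}}$.

\begin{lemma}\label{le:half}
We have $\vol(\cA^{\mathrm{thin}})\le\vol(\cA^{\mathrm{thick}})$.
\end{lemma}

\begin{lemma}\label{le:overlap}
There are absolute constants $c,a>0$ with the following property. For each
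$y\in\bB^n$ there are at most $(2n+3)^a$ mirrors at distance less than $c$ from $y$
on which the foot point of $y$ is thick.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{le:disjoint}]
Let $x\in B_e$ and let $f_1,f_2$ be roots with $\|w_{e,f_i}\|_x<3\eta$. We have to
show that the planes $P_i=\bC e+\bC f_i$ agree. Consider the commutators
$g_i=\tau_e\tau_{f_i}\tau_e^{-1}\tau_{f_i}^{-1}$. In the norm $\|\cdot\|_x$, the
reflection $\tau_{f_i}$ is within $O(\eta)$ of a reflection with root $e$. Hence
$\|g_i-1\|_x=O(\eta)$, with an absolute implied constant. For small $\eta$ the vector
$\tau_{f_i}e$ is neither proportional nor orthogonal to $e$. It follows that
\emph{$e$ is not an eigenvector of $g_i$}.

The $g_i$ have determinant one and generate a discrete group. They act trivially on
the orthogonal complement of the span of $x,e,f_1,f_2$, so they lie in a group
$\mathrm U(k,1)$ with $k\le3$. By the Zassenhaus lemma \cite[Theorem~8.16]{Rag72},
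the elements of a discrete subgroup that lie in a fixed neighborhood of the identity
are contained in a connected nilpotent subgroup. So we can choose $\eta$,
independently of $n$, such that $g_1$ and $g_2$ lie in a connected nilpotent
algebraic group. In such a group the semisimple elements are central and the
unipotent elements form a subgroup.

Each $g_i$ preserves $P_i$, and the image of $g_i-1$ lies in $P_i$. If $P_i$ is
non-degenerate, then $g_i$ is a non-trivial element of $\mathrm{SU}(P_i)$ close to
the identity. If $P_i$ has a radical $\nu$, then $g_i$ is trivial on $\nu$, on
$P_i/\nu$ and on $\bC^{1,n}/P_i$. So there are two possibilities:
\begin{itemize}
\item $g_i$ is semisimple and the image of $g_i-1$ equals $P_i$, or
\item $g_i$ is unipotent and its unique fixed isotropic line $\nu_i$ lies in $P_i$.
\end{itemize}
If $g_1$ is semisimple, then $g_2$ commutes with it and preserves $P_1\cap P_2$.
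This intersection contains $e$ and cannot be $\bC e$, so $P_1=P_2$. The same holds if
$g_2$ is semisimple. If both are unipotent, they lie in a unipotent subgroup of
$\mathrm U(k,1)$, which fixes an isotropic line. Then $\nu_1=\nu_2$ and
$P_1=\bC e+\nu_1=P_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:half}]
Fix $(e,P)$ and put $k=n-1$. According as $\ip{w_P,w_P}$ is positive, negative or
zero, $w_P$ defines a hyperplane, a point or a boundary point of $B_e$. Let $\rho$ be
the corresponding distance function or Busemann function. Then $\|w_P\|_x^2$ is a
constant multiple of $\cosh2\rho$ in the first two cases and of $\exp(2\rho)$ in the
last. So if $U_P(\eta)=\{\rho<\rho_0\}$ is non-empty, then
$\{\rho<\rho_0+1\}\subset U_P(3\eta)$.

The volume of $B_e$ is the product of a measure on the space of gradient lines of
$\rho$ with $J(\rho)\,d\rho$. In the three cases $J(\rho)$ is
\[
\sinh\rho\,\cosh^{2k-1}\rho,\qquad\sinh^{2k-1}\rho\,\cosh\rho,\qquad\exp(2k\rho).
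\]
The stabilizer of $(B_e,P)$ in $\Gamma$ preserves $\rho$ and this product structure.
In each case $J(\rho+1)\ge2J(\rho)$. Hence, modulo the stabilizer, the shell
$U_P(3\eta)\setminus U_P(\eta)$ has at least the volume of $U_P(\eta)$. By
Lemma~\ref{le:disjoint} the shells are disjoint and consist of thick points. We
conclude by summing over the $\Gamma$-orbits of pairs $(B_e,P)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:overlap}]
Choose $c$ with $2\sinh^2(2c)\le\eta^2/2$. Let $e\ne f$ be the roots of two of the
mirrors in question, let $x\in B_e$ be the foot point of $y$, and put
$t=|\ip{e,f}|^2$. Since $d(x,B_f)<2c$ and $x$ is thick, \eqref{eq:w} gives
\begin{equation}\label{eq:t}
2|\ip{x,f}|^2\le\eta^2/2\le1-t.
\end{equation}
So $e$ and $f$ span a definite plane $P$, and $\tau_e,\tau_f$ generate a finite
reflection group of rank two.

We claim that $t$ belongs to a finite set $\Theta\subset[0,1)$ that does not depend
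on $n$ or $\Gamma$. If the group is reducible, then $t=0$. The nineteen primitive
groups \cite{ST54} contribute finitely many values. If the group is imprimitive, each
of the two reflections is either diagonal or has order two and exchanges the two
axes. If one of them is diagonal, then $t=1/2$. Otherwise the group is dihedral of
some order $2m$ and $t=\cos^2(j\pi/m)$ for an integer $j$. In this case $P$ contains
a root $f'$ with $|\ip{e,f'}|=\cos(\pi/m)$. Since $w_{e,f'}$ is proportional to
$w_{e,f}$, thickness and \eqref{eq:t} give
\[
\eta^2\le\|w_{e,f'}\|_x^2
=\sin^2(\pi/m)\Bigl(1+\frac{2|\ip{x,f}|^2}{1-t}\Bigr)\le2\sin^2(\pi/m).
\]
This bounds $m$ and proves the claim.

We finish with the standard polynomial bound for sets of lines with few angles. The
function $u\mapsto\prod_{t\in\Theta}(|\ip{u,e}|^2-t)$ is a polynomial of degree
$a=2|\Theta|$ in $2n+2$ real variables. It is non-zero at $e$ and vanishes at all the
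other roots in question. These polynomials are therefore linearly independent, and
there are at most $(2n+3)^a$ of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirrors}]
We integrate the bound of Lemma~\ref{le:overlap} over $\Gamma\backslash\bB^n$ and
unfold using \eqref{eq:tube}. This gives
\[
\frac\pi n\bigl(\cosh^{2n}c-1\bigr)\vol(\cA^{\mathrm{thick}})
\le(2n+3)^a\vol(\Gamma\backslash\bB^n).
\]
By Lemma~\ref{le:half}, the theorem holds for any $\theta$ with
$\cosh^{-2}c<\theta<1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ball quotients of Deligne--Mostow type}\label{sec:ball}

We finally show that a family of curves needs many mirrors, and we deduce
Theorem~\ref{thm:dim}. Define $R_0$ by $\tanh R_0=0.97$, so that $\sinh^2R_0<16$. For
a unit tangent vector $u$ at $x\in\bB^n$ let $\Delta_u$ be the complex geodesic disc
of radius $R_0$ that is centered at $x$ and tangent to $u$. We give the unit sphere
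its uniform probability measure.

\begin{prop}\label{prop:schwarz}
Let $\Gamma$ be of Deligne--Mostow type and let $x\in\bB^n\setminus D$. Then
$\Delta_u$ meets a mirror of $\Gamma$ with probability at least $1/40$.
\end{prop}

\begin{proof}
Choose a point over $x$ in the covering space of Definition~\ref{def:DM}, with fiber
$X$. Its genus is at least two, since $n\ge2$. The tautological variation at this
point is $\bC\omega\oplus\ol W\subset H^1(X,\bC)$, where $\omega$ is a holomorphic
form with $\int_X|\omega|^2=1$ and $W$ is an $n$-dimensional space of holomorphic
forms. Unit tangent vectors $u$ correspond to forms $\beta\in W$ with
$\int_X|\beta|^2=1$, and
\[
\Delta_u=\{[\omega+s\ol\beta]:|s|<0.97\}.
\]

Suppose that $\Delta_u$ misses $D$. It then lifts to the covering space and defines a
holomorphic map to Teichm\"uller space. Let the Beltrami differential $\nu$ represent
the derivative of this map at $s=0$. The Teichm\"uller metric is the Kobayashi metric
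\cite{Ro71}, so
\[
\Bigl|\int_X\nu\phi\Bigr|\le\frac1{0.97}\int_X|\phi|
\]
for every holomorphic quadratic differential $\phi$. The class $\omega+s\ol\beta$ is
holomorphic on the fiber over $s$. By the first variation formula for periods, its
derivative $\ol\beta$ has, up to sign, the same cup product with holomorphic forms as
the $(0,1)$-form $\nu\omega$. In particular
$|\int_X\nu\,\omega\beta|=\int_X|\beta|^2=1$. Taking $\phi=\omega\beta$ we obtain
\begin{equation}\label{eq:L1}
\int_X|\omega\beta|\ge0.97\qquad\text{whenever }\Delta_u\cap D=\emptyset.
\end{equation}

We now average over $\beta$. Let $\beta_1,\dots,\beta_n$ be an orthonormal basis of
$W$, and let $u_1$ denote a coordinate of a random unit vector in $\bC^n$. Evaluation
at a point of $X$ is a linear form on $W$, so pointwise
$\mathbb E|\beta|=(\sum_j|\beta_j|^2)^{1/2}\,\mathbb E|u_1|$. By Cauchy--Schwarz,
\[
\mathbb E\int_X|\omega\beta|\le\kappa_n:=\sqrt n\;\mathbb E|u_1|.
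\]
The probability that $|u_1|>t$ is $(1-t^2)^{n-1}$. Integrating gives
$\kappa_2=2\sqrt2/3$ and $\kappa_{n+1}/\kappa_n=\sqrt{n(n+1)}/(n+\frac12)<1$. Hence
$\kappa_n<0.943$ for all $n\ge2$. By \eqref{eq:L1} and Markov's inequality,
$\Delta_u$ misses $D$ with probability at most $0.943/0.97<39/40$. The components of
$D$ of codimension at least two are met with probability zero, and all the other
components are mirrors.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Let $\Gamma\subset\PU(1,n)$ be of Deligne--Mostow type. Place $x$ at the origin of
the ball. A mirror at distance $t$ from $x$ is given in suitable unitary coordinates
by $z_1=\tanh t$. It can meet $\Delta_u$ only if $t<R_0$ and $|u_1|>\tanh t$. The
latter event has probability $\cosh^{2-2n}t$. So Proposition~\ref{prop:schwarz}
implies
\begin{equation}\label{eq:sum}
\frac1{40}\le\sum_{e:\ d(x,B_e)<R_0}\cosh^{2-2n}d(x,B_e)
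\qquad\text{for all }x\notin D.
\end{equation}
We integrate over $\Gamma\backslash\bB^n$, unfold using \eqref{eq:tube}, and apply
Theorem~\ref{thm:mirrors}:
\[
\frac1{40}\vol(\Gamma\backslash\bB^n)\le\pi\sinh^2R_0\,\vol(\cA_\Gamma)
\le16\pi C\,\theta^n\vol(\Gamma\backslash\bB^n).
\]
This bounds $n$ by an absolute constant.

For the second statement we may now fix $n$. By \cite{FHR}, a sequence of pairwise
non-commensurable arithmetic lattices $\Gamma_i\subset\PU(1,n)$ converges to $\bB^n$
in the sense of Benjamini--Schramm. That is, for every $t>0$, the proportion of the
volume of $\Gamma_i\backslash\bB^n$ taken by points that some non-trivial element
moves by less than $t$ tends to zero. For a lattice of Deligne--Mostow type,
\eqref{eq:sum} shows that almost every point lies within $R_0$ of a mirror, and is
thus moved by less than $2R_0$ by a reflection. So there is no such sequence of
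lattices of Deligne--Mostow type.
\end{proof}

\begin{thebibliography}{EFW18}
\bibitem[An92]{An92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures
and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[Ant17]{Ant17} S.~Antonakoudis, \emph{Teichm\"uller spaces and bounded
symmetric domains do not mix isometrically}, Geom. Funct. Anal. 27 (2017).
\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo, \emph{A
differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem[BKU24]{BKU24} G.~Baldi, B.~Klingler, E.~Ullmo, \emph{On the distribution of
the Hodge locus}, Invent. Math. 235 (2024).
\bibitem[Bo06]{Bo06} P.~Bonnet, \emph{Minimal invariant varieties and first integrals
for algebraic foliations}, Bull. Braz. Math. Soc. 37 (2006).
\bibitem[BT]{BT} B.~Bakker, J.~Tsimerman, \emph{Functional transcendence of periods
and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.
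\bibitem[BU]{BU} G.~Baldi, D.~Urbanik, \emph{Effective atypical intersections and
applications to orbit closures}, arXiv:2406.16628.
\bibitem[CMS]{CMS} M.~Costantini, M.~M\"oller, J.~Schwab, \emph{Chern classes of linear
submanifolds with application to spaces of $k$-differentials and ball quotients},
arXiv (2023).
\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40
(1971).
\bibitem[Der20]{Der20} M.~Deraux, \emph{A new nonarithmetic lattice in $\PU(3,1)$},
Algebr. Geom. Topol. 20 (2020).
\bibitem[DM86]{DM86} P.~Deligne, G.~D.~Mostow, \emph{Monodromy of hypergeometric
functions and non-lattice integral monodromy}, Publ. Math. IH\'ES 63 (1986).
\bibitem[DPP16]{DPP16} M.~Deraux, J.~Parker, J.~Paupert, \emph{New non-arithmetic
complex hyperbolic lattices}, Invent. Math. 203 (2016).
\bibitem[EFW18]{EFW18} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the
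Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).
\bibitem[FHR]{FHR} M.~Fraczyk, S.~Hurtado, J.~Raimbault, \emph{Benjamini--Schramm
convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.
\bibitem[Fi16]{Fi16} S.~Filip, \emph{Splitting mixed Hodge structures over affine
invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem[GP17]{GP17} S.~Ghazouani, L.~Pirio, \emph{Moduli spaces of flat tori with
prescribed holonomy}, Geom. Funct. Anal. 27 (2017).
\bibitem[HT02]{HT02} J.-M.~Hwang, W.-K.~To, \emph{Volumes of complex analytic
subvarieties of Hermitian symmetric spaces}, Amer. J. Math. 124 (2002).
\bibitem[Ma]{Ma} Y.~Maeda, \emph{Reflective obstructions of unitary modular varieties},
arXiv:2204.01128.
\bibitem[McM03]{McM03} C.~McMullen, \emph{Billiards and Teichm\"uller curves on Hilbert
modular surfaces}, J. Amer. Math. Soc. 16 (2003).
\bibitem[M\"o08]{Mo08} M.~M\"oller, \emph{Linear manifolds in the moduli space of
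one-forms}, Duke Math. J. 144 (2008).
\bibitem[Mos86]{Mos86} G.~D.~Mostow, \emph{Generalized Picard lattices arising from
half-integral conditions}, Publ. Math. IH\'ES 63 (1986).
\bibitem[Rag72]{Rag72} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer (1972).
\bibitem[Rai]{Rai} J.~Raimbault, \emph{Coxeter polytopes and Benjamini--Schramm
convergence}, arXiv:2209.03002.
\bibitem[Ro71]{Ro71} H.~Royden, \emph{Automorphisms and isometries of Teichm\"uller
space}, Ann. of Math. Studies 66 (1971).
\bibitem[Sa65]{Sa65} I.~Satake, \emph{Holomorphic imbeddings of symmetric domains into
a Siegel space}, Amer. J. Math. 87 (1965).
\bibitem[ST54]{ST54} G.~Shephard, J.~Todd, \emph{Finite unitary reflection groups},
Canad. J. Math. 6 (1954).
\bibitem[Th98]{Th98} W.~Thurston, \emph{Shapes of polyhedra and triangulations of the
sphere}, Geom. Topol. Monogr. 1 (1998).
\bibitem[Ve76]{Ve76} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de
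Bertini--Sard}, Invent. Math. 36 (1976).
\bibitem[Yu]{Yu} C.~Yu, \emph{A nonarithmetic lattice from a mirror in the
Couwenberg--Heckman--Looijenga construction}, arXiv:2611.00270.
\end{thebibliography}

\end{document}
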